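\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}

\title[Fano varieties in positive characteristic]{On thresholds, complements and boundedness of Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\epsilon$-lc Fano varieties of any dimension in any positive characteristic. We prove a uniform lower bound for log canonical thresholds of anticanonical $\Q$-divisors, and the existence of $\epsilon/2$-lc complements of bounded index, in two cases: for globally $F$-split varieties, and, assuming resolution of singularities, for varieties with a log canonical complement of bounded index. In both cases, those with strongly $F$-regular singularities form a bounded family.
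\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cascini, Tanaka and Witaszek \cite{CTW} proved Kawamata--Viehweg vanishing for log del Pezzo surfaces in large characteristic. Their argument depends on the boundedness of $\epsilon$-klt del Pezzo surfaces, which goes back to Alexeev \cite{Ale}. To carry it to higher dimension one needs the Borisov--Alexeev--Borisov (BAB) conjecture in positive characteristic: $\epsilon$-lc Fano varieties of a given dimension should form a bounded family.

In characteristic zero, Birkar proved this in two stages. He first constructed log canonical complements of bounded index \cite{Bir19}. He then used them to bound log canonical thresholds of anticanonical $\Q$-divisors from below, as conjectured by Ambro, and to obtain klt complements and boundedness \cite{Bir21}. Both stages use the minimal model programme and vanishing theorems. In large characteristic, the BAB conjecture for threefolds was recently proved by Liu \cite{Liu}; see also Jiang \cite{Jia}, who proves Kawamata--Viehweg vanishing for these threefolds. In arbitrary dimension, boundedness is known under a lower bound on the global $F$-signature \cite{FS}.

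This paper concerns the second stage, in every dimension and every characteristic $p>0$. An \emph{$N$-complement} of a Fano variety $X$ is a $\Q$-divisor $B\ge 0$ such that $(X,B)$ is log canonical and $N(K_X+B)\sim 0$. Part of our results uses the following form of resolution of singularities.

\medskip
\noindent $(\mathrm R_n)$ \emph{Let $W$ be a projective variety of dimension at most $n$ over an $F$-finite field of characteristic $p$, and let $Z\subsetneq W$ be closed. Then there is a proper birational morphism from a regular variety to $W$ such that the exceptional locus and the preimage of $Z$ lie in a simple normal crossing divisor.}
\medskip

This is known for $n\le 3$ \cite{CP}. See \cite{JS} for recent announcements on resolution in higher dimension, on which we do not rely.

\begin{theorem}\label{t-main}
Fix a prime $p$, positive integers $n$ and $N$, and $\epsilon>0$. Then there are positive numbers $c$, $V$ and a positive integer $m$ with the following property.

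Let $X$ be an $\epsilon$-lc Fano variety of dimension $n$ over an algebraically closed field of characteristic $p$. Assume that
\begin{enumerate}
\item[(a)] $X$ is globally $F$-split, or
\item[(b)] $X$ has an $N$-complement and $(\mathrm R_n)$ holds.
\end{enumerate}
Then:
\begin{enumerate}
\item $(X,cD)$ is log canonical for every effective $D\sim_\Q -K_X$;
\item $X$ has an $m$-complement $B$ such that $(X,B)$ is $\epsilon/2$-lc;
\item $(-K_X)^n\le V$, and $|-mK_X|$ defines a birational map.
\end{enumerate}
\end{theorem}

Statement (1) is Ambro's conjecture for these varieties. From it we deduce boundedness under a local assumption on the singularities.

\begin{theorem}\label{t-bounded}
The varieties in Theorem \ref{t-main} whose local rings are strongly $F$-regular form a bounded family over $\mathbb F_p$.
\end{theorem}

No bound on the Cartier index, the multiplicities or the $F$-signatures is assumed. Thus, given $(\mathrm R_n)$, boundedness of complements implies Ambro's conjecture for $\epsilon$-lc Fano varieties in characteristic $p$. It also implies the BAB conjecture for those with strongly $F$-regular singularities.

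These results fall short of the full BAB conjecture. We do not construct log canonical complements, and we do not know how to remove $F$-regularity from Theorem \ref{t-bounded}. Our constants are not effective and may depend on $p$.

Theorem \ref{t-main} is proved in Section \ref{s-main}, and Theorem \ref{t-bounded} in Section \ref{s-bounded}.

\subsection{Sketch of the proof}
We use neither the minimal model programme nor Kodaira-type vanishing. We work instead with the Frobenius trace on the anticanonical ring. Take a sequence of varieties as in Theorem \ref{t-main}, and let $H=-\ell K_X$, where $\ell$ is just large enough for the Seshadri constant to force $|H|$ to be birational.

\begin{enumerate}
\item[(I)] We construct a rational fibration whose generic fibre $F$ has bounded $H$-volume. Its base is so large that the restricted anticanonical ring of $F$ is stable under the trace, up to a negligible error (Section \ref{s-fibration}).
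\item[(II)] We bound thresholds on $F$ from below (Section \ref{s-threshold}). If this fails, the limit of the fibres carries a valuation of non-positive log discrepancy. Under (a) or (b), this discrepancy is computed by a Frobenius splitting of the function field, which forces the valuation to be Abhyankar. Diophantine approximation then gives a divisor over $X$ with log discrepancy less than $\epsilon$.
\item[(III)] Combining (I) and (II), we show that $\ell$ is bounded and that the base is a point.
\item[(IV)] For Theorem \ref{t-bounded}, we degenerate the powers of the ideal of a smooth point of the anticanonical cone. The threshold bound then gives a section of bounded degree which does not vanish at a prescribed point.
\end{enumerate}

Several of the ideas come from earlier work. In characteristic zero, gaps between Seshadri constants and volumes give fibrations by \cite{HK,AI}. The use of the trace to separate jets is from \cite{MS}, and its use to define log discrepancies of valuations is from \cite{Can}. Step (II) replaces, in our setting, a quasi-monomiality statement of the kind conjectured in \cite{JM} and proved in characteristic zero in \cite{Xu}. It rests on the link between Frobenius and Abhyankar valuations in \cite{DS}. The degeneration in (IV) is in the spirit of \cite{BL}.

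\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p$, and $q=p^e$ always denotes a power of $p$. The hypotheses of our theorems are preserved when $k$ is enlarged, and the conclusions descend, by specialisation. So we assume that $k$ is uncountable.

Throughout, $X$ is a klt Fano variety of dimension $n\ge1$, with function field $K$, and $L=-K_X$.

\subsection{The anticanonical ring}
Let $\KK_m=(\Omega^n_K)^{\otimes -m}$ be the space of rational sections of $mL$. Put
\[
\KK=\bigoplus_{m\in\Z}\KK_m\ \supset\ R=\bigoplus_{m\ge 0}H^0(X,mL).
\]
Let $\mathcal C$ be the Cartier operator on $\Omega^n_K=\KK_{-1}$. Define an additive map $\Phi\colon\KK\to\KK$ by $\Phi(h^p\eta)=h\,\mathcal C(\eta)$ for $h$ homogeneous and $\eta\in\Omega_K^n$, and by $\Phi=0$ in degrees not congruent to $-1$ modulo $p$. Then $\Phi^e(h^qg)=h\Phi^e(g)$ and $\Phi^e(R_{qm+q-1})\subset R_m$. On sections, $\Phi^e$ is the trace of Frobenius.

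A \emph{splitting of level $q$} is an element $\theta\in\KK_{q-1}$ with $\Phi^e(\theta)=1$. In that case $\theta^{(q^s-1)/(q-1)}$ is a splitting of level $q^s$. The variety $X$ is globally $F$-split if and only if $R_{p-1}$ contains a splitting.

In a regular local ring of dimension $r$ we have
\begin{equation}\label{e-powers}
\mathfrak m^{q(j+r-1)}\subset(\mathfrak m^j)^{[q]}.
\end{equation}
Let $\operatorname{Sesh}(L)$ be the Seshadri constant of $L$ at a very general point, and set
\[
\ell=\lfloor 2(n+1)/\operatorname{Sesh}(L)\rfloor+1,\qquad H=\ell L.
\]
Either $\ell=1$ or $\operatorname{Sesh}(H)\le 4(n+1)$.

For $m\ge\ell$, the system $R_m$ is birational, by the argument of \cite{MS}. Indeed, the Seshadri constant of $mL$ at a pair of very general points exceeds $n+1$. So for $q\gg0$, the space $R_{qm+q-1}$ surjects onto $\mathcal O/\mathfrak m^{q(n+1)}$ at both points simultaneously. Applying $\Phi^e$ and \eqref{e-powers}, we see that $R_m$ separates $1$-jets at both points.

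Choose $s_0,\dots,s_n\in R_\ell$ such that the functions $x_i=s_i/s_0$ form a $p$-basis of $K$. Put
\[
dx=dx_1\wedge\dots\wedge dx_n,\qquad \gamma=s_0^{n+1}dx\in R_{(n+1)\ell-1}.
\]
For $\alpha\in\{0,\dots,q-1\}^n$, let $r_\alpha=\gamma\, s_0^{(q-1)(n+1)}\prod_i x_i^{q-1-\alpha_i}\in R$. Expanding in the $p$-basis gives, for every $g\in\KK_{qm}$,
\begin{equation}\label{e-expand}
\gamma^qg=\sum_\alpha x^\alpha g_\alpha^q,\qquad g_\alpha=\Phi^e(r_\alpha g)\in\KK_{m+(n+1)\ell-1}.
\end{equation}

\subsection{Log discrepancies of valuations}
Valuations are real-valued and trivial on $k$. A valuation $v$ of $K$ extends to homogeneous elements of $\KK$, by giving value zero to local generators of Cartier multiples of $L$ at its centre. Then $v\ge0$ on $R$. Write $v(R_m)$ for the minimum of $v$ on $R_m$. We claim that
\begin{equation}\label{e-base}
v(R_m)\le v(\gamma s_0^n)\qquad\text{for } m\ge (n+1)\ell.
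\end{equation}
Put $m'=m-(n+1)\ell+1$. Since $L$ is ample, there are $g\in R_{qm'}$ with $v(g)$ bounded as $q\to\infty$. By \eqref{e-expand}, some $g_\alpha\in R_m$ has $v(g_\alpha)\le v(\gamma s_0^n)+v(g)/q$. This proves the claim.

Following \cite{Can}, define
\[
A(v)=\sup\{v(\theta)/(q-1)\mid \theta\text{ is a splitting of level }q>1\}.
\]
If $g$ is homogeneous and $\Phi^e(g)\ne0$, then $g/\Phi^e(g)^q$ is a splitting. Hence
\begin{equation}\label{e-trace}
v(\Phi^e(g))\ge v(g)/q-(1-1/q)A(v).
\end{equation}

Let $\mathcal O$ be a regular local ring, essentially of finite type over $k$, with fraction field $K$. Complete a regular system of parameters $t_1,\dots,t_r$ by units to a $p$-basis $t_1,\dots,t_n$ of $\mathcal O$, and put $\dlog t=\bigwedge_i dt_i/t_i$. If $v$ is monomial in $t_1,\dots,t_r$, then
\begin{equation}\label{e-monomial}
A(v)=-v(\dlog t).
\end{equation}
To see this, write $f=\sum f_\alpha^qt^\alpha$ with $0\le\alpha_i<q$. Then $v(f)=\min v(f_\alpha^qt^\alpha)$ and $\mathcal C^e(f\dlog t)=f_0\dlog t$. So the splitting $(\dlog t)^{1-q}$ attains the supremum. In particular, $A(\ord_E)$ is the usual log discrepancy of a divisor $E$ over $X$.

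\begin{lemma}\label{l-abh}
Let $K_0$ be a finitely generated extension of an $F$-finite field $\kappa$, and let $w$ be a valuation of $K_0$ trivial on $\kappa$. Let $\varphi\colon K_0\to K_0$ be a non-zero $p^{-1}$-linear map. If $w$ attains a maximum on $\varphi^{-1}(1)$, then $w$ is Abhyankar over $\kappa$.
\end{lemma}

\begin{proof}
Let $f$ attain the maximum and put $\psi(g)=\varphi(fg)$. Then $\psi(1)=1$ and $w(\psi(g)^p)\ge w(g)$ for all $g$.

Any proper $K_0^p$-subspace $U\subset K_0$ is killed by $g\mapsto\psi(ag)$ for some $a\ne0$. For $u\in U$ we have $\psi(a(a^{-1}+u))=1$, so $w(a^{-1}+u)\le w(a^{-1})$. Thus $a^{-1}$ is orthogonal to $U$. By induction, $K_0$ has an orthogonal basis over $K_0^p$.

Let $\Gamma$ be the value group and $\kappa_w$ the residue field. We obtain
\[
[\kappa:\kappa^p]\,p^{\operatorname{trdeg}K_0/\kappa}\le[\Gamma:p\Gamma]\,[\kappa_w:\kappa_w^p]\le[\kappa:\kappa^p]\,p^{\dim_\Q\Gamma\otimes\Q+\operatorname{trdeg}\kappa_w/\kappa}.
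\]
So equality holds in Abhyankar's inequality.
\end{proof}

\subsection{Filtrations}
Let $k\subset\kappa\subset K$ be a subfield, and let $S=\kappa R\subset\KK$ be the $\kappa$-span of $R$. All elements in this subsection are homogeneous.

A \emph{filtration} on $S$ is a function $\chi$ with values in $[0,\infty]$ such that $\chi(0)=\infty$, $\chi(1)=0$, $\chi(gh)\ge\chi(g)+\chi(h)$, and $\chi(g+h)\ge\min\{\chi(g),\chi(h)\}$ when $\deg g=\deg h$. Then $\hat\chi(g)=\lim\chi(g^j)/j$ is a filtration with $\hat\chi\ge\chi$. It is \emph{power-multiplicative}, that is, $\hat\chi(g^j)=j\hat\chi(g)$. We call $\chi$ \emph{proper} if $\hat\chi(g)<\infty$ for all $g\ne0$.

We call $0\neq f\in S$ \emph{good} if, for every homogeneous prime $P\not\ni f$ and every $0\ne g\in S$, there are $e>0$ and $h\in S$ with $\Phi^e(gh)\in S\setminus P$. Non-zero multiples of good elements are good.

Good elements exist. For suitable $f$ we have $S_f=\mathcal O[(dx)^{\pm1}]$, where $\mathcal O$ is regular with $p$-basis $x_1,\dots,x_n$, and such a ring $\mathcal O$ is strongly $F$-regular. If $\kappa=k$ and the local rings of $X$ are strongly $F$-regular, then every $f\ne0$ of positive degree is good.

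The next lemma adapts Berkovich's proof that a Banach ring has non-empty spectrum \cite[Theorem 1.2.1]{Ber}.

\begin{lemma}\label{l-val}
Let $\chi$ be a proper filtration on $S$. Let $0\ne\sigma\in S$, $D\in\Z_{>0}$ and $a\in\R$. Assume that, for all $g\in S$ and all $q$,
\[
\Phi^e(\sigma^{\lceil q/D\rceil}g)\in S\quad\text{and}\quad\chi\big(\Phi^e(\sigma^{\lceil q/D\rceil}g)\big)\ge\chi(g)/q-a.
\]
Let $f$ be a good multiple of $\sigma$. Then there are a valuation $v$ of $K$, trivial on $\kappa$, and a number $\lambda\ge0$ such that $\nu=v+\lambda\deg$ satisfies
\[
\nu\ge\chi,\qquad \nu(f)=\hat\chi(f),\qquad A(v)+\lambda\le a+\nu(\sigma)/D.
\]
\end{lemma}

\begin{proof}
Let $\theta$ be a splitting of level $q$, and take $0\ne c\in S$ with $c\theta\in S$. Put
\[
E=D(q-1),\qquad c_1=c\sigma,\qquad b_1=(c_1^{q-1}\theta)^D\sigma^{1-q}\in S.
\]
We first show that $\rho=\hat\chi$ satisfies
\begin{equation}\label{e-rho}
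\rho(h^Eb_1)\le\rho(h^Ec_1^E)+Ea\qquad\text{for all }h\in S.
\end{equation}
Write $M=(q^s-1)/(q-1)=DM'+r$ with $0\le r<D$, and put $h_1=hc_1$. The element
\[
h_1^{q^s}\theta^M=(h^Eb_1)^{M'}\sigma^{(q-1)M'}h_1(h_1^{q-1}\theta)^r
\]
is divisible in $S$ by $(h^Eb_1)^{M'}\sigma^{\lceil q^s/D\rceil}$, and $\Phi^{es}$ sends it to $h_1$. Hence $\chi(h_1)\ge\chi((h^Eb_1)^{M'})/q^s-a$. Letting $s\to\infty$ gives \eqref{e-rho}.

For a power-multiplicative filtration $\rho$ and an element $g$ with $\rho(g)<\infty$, put
\[
\rho_g(h)=\lim_{j\to\infty}\big(\rho(g^jh)-j\rho(g)\big).
\]
The sequence is non-decreasing. The limit is a power-multiplicative filtration with $\rho_g\ge\rho$ and $\rho_g(gh)=\rho(g)+\rho_g(h)$. If $\rho$ satisfies \eqref{e-rho}, then so does $\rho_g$.

Consider the power-multiplicative filtrations $\rho\ge\hat\chi$ which satisfy \eqref{e-rho} for all $\theta$ and $c$, and for which $\rho(fh)=\hat\chi(f)+\rho(h)$ for all $h$. This set contains $\hat\chi_f$ and is closed under suprema of chains. Let $\nu$ be a maximal element. Then $\nu_g=\nu$ whenever $\nu(g)<\infty$, so $\nu(gh)=\nu(g)+\nu(h)$ for all $g,h$.

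The elements with $\nu=\infty$ span a homogeneous prime $P$, which contains neither $f$ nor $\sigma$. Suppose that $0\ne g\in P$, and choose $b=\Phi^e(gh)\in S\setminus P$. For $\theta=gh/b^q$ and $c=b^q$ we have $b_1\in P$ and $c_1\notin P$, contradicting \eqref{e-rho}. So $P=0$.

Thus $\nu=v+\lambda\deg$ for a valuation $v$ of $K$ and some $\lambda\in\R$. Since $\nu\ge0$ on $S$, the valuation $v$ is trivial on $\kappa$ and $\lambda\ge0$. Finally, \eqref{e-rho} with $h=1$ reads $\nu(\theta)/(q-1)\le a+\nu(\sigma)/D$.
\end{proof}

\subsection{Ultraproducts}
In Sections \ref{s-fibration} and \ref{s-threshold} we fix a sequence $(X_i)$ of varieties as in Theorem \ref{t-main} and a non-principal ultrafilter. We may assume that all the $X_i$ satisfy (a), or that all satisfy (b).

An \emph{internal} object is a sequence of objects attached to the $X_i$, modulo the ultrafilter. We drop the index, so that $X$, $k$, $K$, $R$ and $\ell$ are internal, and statements about them are read termwise. An internal real number is \emph{finite} if it is bounded along the ultrafilter, and then $\st$ denotes its limit. It is \emph{infinitesimal} if this limit is zero. The word \emph{standard} refers to ordinary numbers, and to ordinary finitely generated algebra over an ultraproduct field.

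\section{A fibration with bounded fibres}\label{s-fibration}

\begin{proposition}\label{p-fib}
There is an internal field $k\subset\kappa\subset K$ with the following properties, where $d=\operatorname{trdeg}K/\kappa$, $S=\kappa R$ and $F=\Proj S\subset X_\kappa$.
\begin{enumerate}
\item The number $H^d\cdot F$, computed over $\kappa$, is finite.
\item If $d=0$, then $\ell=1$.
\item There are a homogeneous $0\ne\sigma\in S$ and an integer $D>0$ such that $\deg\sigma/(D\ell)$ is infinitesimal and $\Phi^e(\sigma^{\lceil q/D\rceil}S)\subset S$ for all $q$.
\item If $d<n$, there is a proper filtration $\chi$ on $S$ with $\chi(\sigma)\ge D$ and $\chi(\Phi^e(\sigma^{\lceil q/D\rceil}g))\ge\chi(g)/q-n$ for all $q$ and all homogeneous $g\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $H^n$ is finite, take $\kappa=k$ and $\sigma=D=1$. So assume that $H^n$ is infinite.

Let $\xi$ be the tautological $K$-point of $X_K$. For a standard integer $t>0$, consider the graded linear series
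\[
\mathcal S_t=\bigoplus_m\{g\in R_{m\ell}\otimes_kK\mid\ord_\xi g\ge tm\}.
\]
Its volume is at least $H^n-t^n$. Let $B_t$ be its stable base locus. For a subvariety $Z\subset X_K$ through $\xi$, let $\mu_t(Z)$ be the infimum of $\ord_Z(g)/m$ over $g\in\mathcal S_{t,m}$ and $m>0$. Multiplying sections by powers of $s_0$ shows that $\mu_t(Z)/t$ is non-decreasing in $t$.

\medskip
\noindent\textbf{Step 1.} \emph{If $\xi\in Z\subset B_t$, then $\mu_{t'}(Z)\ge1$ for $t'=(n+2)t+n+1$.}

Suppose not. For $q\gg0$ there is then $g\in R_{q\ell}\otimes K$ with $\ord_Zg<q$ and $\ord_\xi g\ge q(t'-1)$. Apply \eqref{e-expand} in the first factor, and expand in the $p$-basis in the second. This gives
\[
\gamma^qg=\sum(x^\alpha\otimes x^{\alpha'})\,g_{\alpha,\alpha'}^q,\qquad g_{\alpha,\alpha'}\in R_{(n+2)\ell-1}\otimes K.
\]
Since $\gamma$ does not vanish at $\xi$, some $g_{\alpha,\alpha'}$ does not vanish on $Z$. The elements $x^\alpha\otimes x^{\alpha'}$ form a basis of $\mathcal O_{X_K,\xi}$ over its $q$-th powers. So \eqref{e-powers} gives $\ord_\xi g_{\alpha,\alpha'}\ge(n+2)t$. Hence $g_{\alpha,\alpha'}^\ell\in\mathcal S_t$, which contradicts $Z\subset B_t$.

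\medskip
\noindent\textbf{Step 2.} \emph{If $Z\ni\xi$ is a component of $B_t$ of codimension $b$, then}
\begin{equation}\label{e-drop}
\mu_t(Z)^b\,(H^{n-b}\cdot Z)\le H^n-\vol(\mathcal S_t)\le t^n.
\end{equation}

Take $m$ sufficiently divisible and blow up the base ideal $\mathfrak b$ of $\mathcal S_{t,m}$. Write the pullback of $mH$ as $M+E$, where $M$ is the free part. Since $M$ and $H$ are nef,
\[
(mH)^n-M^n\ge E\cdot M^{b-1}\cdot(mH)^{n-b}.
\]
The pushforward of $E\cdot M^{b-1}$ is represented by an effective cycle. Its coefficient along $Z$ is the multiplicity of $\mathfrak b$ at the generic point of $Z$, which is at least $(m\mu_t(Z))^b$. By Fujita approximation for graded linear series \cite{LM}, we have $\liminf M^n/m^n\ge\vol(\mathcal S_t)$. This proves \eqref{e-drop}.

\medskip
\noindent\textbf{Step 3.} \emph{Construction of $\kappa$, and proof of (1) and (2).}

Let $d<n$ be the maximum of $\dim_\xi B_t$ over standard $t$, and put $b=n-d$. If $\ell>1$, there is a curve through a very general point whose $H$-degree is less than $4n+5$ times its multiplicity there. Then $\dim_\xi B_{4n+5}\ge1$, so $d\ge1$.

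Choose $t_0$ and a $d$-dimensional subvariety $Z$ with $\xi\in Z\subset B_{t_0}$. It is a component of $B_t$ for every standard $t\ge t_0$. By Step 1, there is a standard $t_1\ge t_0$ with
\begin{equation}\label{e-mu}
\mu_t(Z)\ge t/t_1\qquad\text{for }t\ge t_1.
\end{equation}
By Step 2, the number $\delta=H^d\cdot Z$ is finite.

Let $\Gamma\subset X\times X$ be the closure of $Z$. It contains the diagonal. Let $(y,x)$ be a very general closed point of $\Gamma$, so that both $x$ and $y$ are very general in $X$. Write $Z(x)$, $B_t(x)$ and $\mathcal S_t(x)$ for the objects obtained by specialising $\xi$ to $x$, with $Z(x)$ reduced. Every component of $Z(x)$ contains $x$, because $\xi$ is a rational point of $Z$.

By \eqref{e-mu}, we have $\mathcal S_{t_0t_1}(x)\subset\mathcal S_{t_0}(y)$, so $Z(y)\subset B_{t_0t_1}(x)$. Near $y$, the latter set coincides with one component of $Z(x)$. Hence $Z(y)$ equals this component. Thus $Z$ is geometrically irreducible and $Z(y)=Z(x)$.

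Let $\kappa$ be the field of $h\in K$ such that $h(y)=h(x)$ on $\Gamma$. Choose $g_1,\dots,g_d\in R_\ell/s_0$ which are algebraically independent on $Z$ over $K$. They are then algebraically independent over $\kappa$, and
\[
1\le[K(Z):K(g_1,\dots,g_d)]\le\delta.
\]

Given $h\in K$, let $P\in K[T_1,\dots,T_d,T]$ be the irreducible equation of $(g_1,\dots,g_d,h)$ on $Z$, scaled to have a coefficient equal to $1$. Its specialisations at $x$ and $y$ have the same degree, and both are powers of an equation of the image of $Z(x)=Z(y)$. So they are equal, and $P$ has coefficients in $\kappa$.

Restricting to the diagonal, we see that every $h\in K$ has degree at most $\delta$ over $\kappa(g_1,\dots,g_d)$. Since $[K:K^p]=p^n$, it follows that $[K:\kappa(g_1,\dots,g_d)]\le\delta^{n+1}$. In particular $\operatorname{trdeg}K/\kappa=d$, which gives (2).

The variety $F$ therefore has at most $\delta^{n+1}$ geometric components, counted with multiplicity. They are conjugate, and one of them is the reduction of $Z_{\overline K}$. So $H^d\cdot F\le\delta^{n+2}$, which proves (1).

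\medskip
\noindent\textbf{Step 4.} \emph{Expansion along $F$.}

Let $z_1,\dots,z_b$ be a separating transcendence basis of $\kappa/k$, and put $y_i=1\otimes z_i-z_i\otimes1$. Taylor expansion in the second factor gives an injective ring homomorphism
\[
R\otimes_k\kappa\to S[[y_1,\dots,y_b]].
\]
Order the monomials by degree, and then lexicographically. Let $S^\beta$ be the set of coefficients of $y^\beta$ in those elements whose expansion involves no smaller monomial. These are homogeneous ideals of $S$, with $S^0=S$ and $S^\beta S^{\beta'}\subset S^{\beta+\beta'}$.

Let $\Phi_\kappa$ be the Cartier operator of $\kappa$, trivialised by $dz_1\wedge\dots\wedge dz_b$. The operator $\Phi\otimes\Phi_\kappa$ preserves $R\otimes\kappa$. After wedging with a top form of $K$, we may replace $d(1\otimes z_i)$ by $dy_i$. So this operator acts on expansions by
\[
\sum_\beta g_\beta y^\beta\mapsto\sum_\beta\Phi(g_{p\beta+(p-1)\mathbf 1})y^\beta,\qquad\mathbf 1=(1,\dots,1).
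\]
Consequently
\begin{equation}\label{e-beta}
\Phi^e(S^{q\beta+(q-1)\mathbf 1})\subset S^\beta.
\end{equation}

Let $Q\subset\R^b$ be the closure of $\{\beta/m\mid S^\beta_{m\ell}\ne0\}$. It is convex. It is also compact, since orders of vanishing grow at most linearly with the degree. We claim that its inradius is infinite.

An element of $R_{m\ell}\otimes\kappa$ of order at least $tm$ in $y$ lies in $\mathcal S_{t,m}$. So for standard $t\ge t_1$, \eqref{e-drop} and \eqref{e-mu} give
\[
\sum_{|\beta|<tm}\dim_\kappa S^\beta_{m\ell}\ge\big((t/t_1)^b+o(1)\big)\frac{m^n}{n!}
\]
for large divisible $m$. Each summand is at most $(H^d\cdot F+o(1))m^d/d!$. Hence $Q\cap\{|\beta|\le t\}$ has volume at least $ct^b$, where $c>0$ is standard and independent of $t$. As this set is convex of diameter at most $2t$, it contains a ball of radius $c't$, with $c'>0$ standard and independent of $t$. The claim follows.

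\medskip
\noindent\textbf{Step 5.} \emph{Proof of (3) and (4).}

Choose $0\ne\sigma_i\in S^{\beta_i}_{m\ell}$, for $0\le i\le b$, such that the simplex with vertices $\beta_i/m$ has infinite inradius. Choose $I>0$ such that $I\Z^b$ lies in the lattice spanned by the $\beta_i-\beta_0$. Let $a\in R$ be a homogeneous common denominator of the $z_i$. Then $ay_i\in R\otimes\kappa$, so $a^{bI}\in S^\beta$ for all $\beta\in\{0,\dots,I\}^b$.

For $M\gg0$, put $\sigma=(\sigma_0\cdots\sigma_b)^Ma^{bI}$. Then $\sigma\in S^\beta$ for every lattice point $\beta$ of the simplex with vertices $M\beta_i$ whose distance from the boundary is at least $bI$. These points include a cube $\beta_*+\{0,\dots,D\}^b$ with $\deg\sigma/(D\ell)$ infinitesimal.

The exponents $\beta'$ with $\sigma^{\lceil q/D\rceil}\in S^{\beta'}$ cover all residue classes modulo $q$. So if $g\in S^\beta$, then \eqref{e-beta} gives $\Phi^e(\sigma^{\lceil q/D\rceil}g)\in S^{\beta''}$ for some $\beta''$ with $|\beta''|\ge|\beta|/q-b$. This proves (3). It also proves (4), with
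\[
\chi(g)=\sup\Big\{t\ \Big|\ g\in\sum_{|\beta|\ge t}S^\beta\Big\},
\]
which is proper because $Q$ is compact.
\end{proof}

\section{Thresholds on the generic fibre}\label{s-threshold}

We keep the notation of Proposition \ref{p-fib}. This section contains the only use of the $\epsilon$-lc assumption in bounding thresholds.

\begin{proposition}\label{p-alpha}
There is a standard $C\ge1$ such that
\[
v(g)\le C\,\frac{\deg g}{\ell}\,A(v)
\]
for every internal valuation $v$ of $K$ trivial on $\kappa$, and every non-zero homogeneous $g\in S$ of positive degree.
\end{proposition}

\begin{proof}
We may assume that $d\ge1$ and that $v$ is non-trivial. Then $v(g)>0$ for some $g$. So if the statement fails, there are $v$ and $g$ such that $T=\ell\,v(g)/\deg g$ is positive and $A(v)/T$ is negative or infinitesimal. We derive a contradiction in four steps.

\medskip
\noindent\textbf{Step 1.} \emph{The standard function field.}

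Choose a transcendence basis $g_1,\dots,g_d\in R_\ell/s_0$ of $K/\kappa$. The degree of $K$ over the internal field they generate is at most $H^d\cdot F$, which is finite. Hence finitely many elements $g_1,\dots,g_M\in R_\ell/s_0$ generate $K$ internally. Let $K_0=\kappa(g_1,\dots,g_M)$ be the ordinary subfield that they generate.

Let $h$ be a quotient of two elements of $S_m$, where $m/\ell$ is finite. The irreducible relation between $g_1,\dots,g_d,h$ has degree at most $\max\{1,m/\ell\}(H^d\cdot F)$ in each variable, so it is a standard polynomial. In particular, $K_0$ has transcendence degree $d$ over $\kappa$.

By \cite{vdDS}, a prime ideal of a polynomial ring over $\kappa$ generates a prime ideal of the same dimension in the internal polynomial ring. So every standard model of $K_0$ defines an internal model of $K$. The same holds for $K_0(h)$, and comparing degrees gives $h\in K_0$.

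It follows that $x_1,\dots,x_n\in K_0$. They form a $p$-basis of $K_0$, since $[\kappa:\kappa^p]=p^{n-d}$. Thus
\[
\varphi(f)=\mathcal C(f\,dx)/dx
\]
preserves $K_0$. If $\varphi^e(f)=1$, then $f(dx)^{1-q}$ is a splitting, so
\begin{equation}\label{e-phi}
v(f)\le(q-1)\big(A(v)+v(dx)\big).
\end{equation}
Note that $v(dx)=v(\gamma)-(n+1)v(s_0)$.

\medskip
\noindent\textbf{Step 2.} \emph{A limit valuation.}

Fix a standard regular algebra $\mathcal O=\kappa[o_1,\dots,o_j]$ with fraction field $K_0$ and $p$-basis $x_1,\dots,x_n$. Put
\[
\|v\|=v(\gamma s_0^n)+\sum_i|v(o_i)|.
\]
Suppose that $v$ is scaled so that $\|v\|\le1$ and $A(v)\le1$. We claim that $v$ is finite on $K_0^\times$ and that $T$ is finite.

For $0\ne f\in\mathcal O$, strong $F$-regularity gives $h\in\mathcal O$ and a standard $e$ with $\varphi^e(fh)=1$. Both $v(f)$ and $v(h)$ have finite lower bounds, so \eqref{e-phi} shows that $v(f)$ is finite. Together with \eqref{e-base}, this shows that $v$ is finite on $S_m\setminus\{0\}$ for $m=(n+3)\ell-1$.

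For $q\gg0$, multiply $\sigma^{\lceil q/D\rceil}g^{\lfloor q\ell/\deg g\rfloor}$ by an element of $R$ to get $0\ne g'\in S_{2q\ell}$. Some term $g'_\alpha$ in \eqref{e-expand} is non-zero. It lies in $S_{(n+3)\ell-1}$ by Proposition \ref{p-fib}(3). By \eqref{e-trace}, we have $v(g'_\alpha)\ge T-2$ for $q\gg0$. So $T$ is finite, as claimed.

By scaling, $T\le C_0(\|v\|+\max\{A(v),0\})$ for some finite $C_0$. Our choice of $v$ therefore allows us to assume that $\|v\|=1$ and that $A(v)$ is negative or infinitesimal.

Let $w=\st\circ\, v$. This is a valuation of $K_0$ trivial on $\kappa$. Put $\tau=\st v(dx)$. By \eqref{e-phi},
\begin{equation}\label{e-tau}
w(f)\le(p-1)\tau\qquad\text{for all }f\in K_0\text{ with }\varphi(f)=1.
\end{equation}

Let $h\in\{\gamma,s_0\}$ and $j\ge n+1$. For any valuation $v'$, \eqref{e-base} gives
\begin{equation}\label{e-approx}
v'(h)-\frac{v'(\gamma s_0^n)}j\le\max_{0\ne h'\in R_{j\deg h}}\frac{v'(h^j/h')}j\le v'(h).
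\end{equation}
For standard $j$, the functions $h^j/h'$ lie in $K_0$. So if $w$ were trivial, $\|v\|$ would be infinitesimal. Hence $w$ is non-trivial.

\medskip
\noindent\textbf{Step 3.} \emph{The valuation $w$ is Abhyankar.}

By Lemma \ref{l-abh}, it is enough to show that equality is attained in \eqref{e-tau}.

In case (a), let $\theta\in R_{p-1}$ be a splitting. Then
\[
f=\theta(dx)^{p-1}=\theta\gamma^{p-1}/s_0^{(n+1)(p-1)}
\]
lies in $K_0$, and $\varphi(f)=1$. Since $v(\theta)\ge0$, we get $w(f)\ge(p-1)\tau$.

In case (b), let $B=\frac1N\divi\zeta$ be an $N$-complement, where $\zeta\in R_N$. As before, $f=\zeta(dx)^N$ lies in $K_0$ and $w(f)\ge N\tau$. Apply $(\mathrm R_n)$ to a standard projective model of $K_0$. We obtain a regular local ring dominated by $w$, with parameters $t_1,\dots,t_r$, such that the divisors of $f$ and $dx$ are supported on $t_1\cdots t_r=0$.

Complete the parameters by units to a $p$-basis, and put $u=dx/\dlog t$. Then $\varphi(u^{p-1})=1$, and $u^N/f$ is a unit times $\prod t_i^{a_i}$. Each $t_i=0$ defines an internal divisor $E_i$ over $X$. By \eqref{e-monomial},
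\[
a_i=N\big(A(\ord_{E_i})-\ord_{E_i}(B)\big)\ge0.
\]
Hence $w(u)\ge w(f)/N\ge\tau$, as required.

\medskip
\noindent\textbf{Step 4.} \emph{A divisor with small log discrepancy.}

We use local uniformisation of Abhyankar valuations over an arbitrary ground field \cite{Cut}. It gives a regular local ring $\mathcal O'$, essentially of finite type over $\kappa$ and with fraction field $K_0$, which is dominated by $w$ and has parameters $t_1,\dots,t_r$ whose values are linearly independent over $\Q$.

For $\mathbf b\in\R^r_{>0}$, let $v_{\mathbf b}$ be the internal monomial valuation of $K$ with these parameters and weights $\mathbf b$. Then $w=v_{\mathbf a}$ on $K_0$, where $\mathbf a=(w(t_i))_i$.

We claim that $\mathbf b\mapsto v_{\mathbf b}(h)$ is finite and Lipschitz near $\mathbf a$, with a standard constant, for $h\in\{\gamma,s_0\}$. Let $W$ be a standard projective model having $\mathcal O'$ as a local ring, with hyperplane class $G$. The coordinates of $W$ lie in $K_0$. So $m_0H-G$ is effective on a common model of $W$ and $F$, for some standard $m_0$. As both classes are nef, $H\cdot G^{d-1}\le m_0^{d-1}(H^d\cdot F)$ is finite.

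Therefore, for every internal $j$ and every $0\ne h'\in R_{j\deg h}$, the zeros and poles of $h^j/h'$ on $W$ have degree at most $C_1j$, with $C_1$ standard. So $h^j/h'=P/P'$, where $P$ and $P'$ lie in the internal local ring and have order at most $C_1j$. Near $\mathbf a$ we have
\[
v_{\mathbf a}(P)\le C_2\ord P,\qquad |v_{\mathbf b}(P)-v_{\mathbf a}(P)|\le C_2|\mathbf b-\mathbf a|\ord P,
\]
with $C_2$ standard, and likewise for $P'$. Since $v_{\mathbf b}(h)$ is the supremum of the numbers $v_{\mathbf b}(h^j/h')/j$, the claim follows.

Now apply \eqref{e-approx} to $v$ and $v_{\mathbf a}$, for all standard $j$. The two valuations have the same standard part on $K_0$, so $\st v_{\mathbf a}(dx)=\tau$.

Put $u=dx/\dlog t\in K_0$, for a $p$-basis of $\mathcal O'$ extending $t_1,\dots,t_r$ by units. By \eqref{e-monomial},
\[
A(v_{\mathbf b})=v_{\mathbf b}(u)-v_{\mathbf b}(dx).
\]
This function is homogeneous of degree one, and Lipschitz near $\mathbf a$ with a standard constant $C_3$. Applying \eqref{e-tau} to $u^{p-1}$ gives $\st A(v_{\mathbf a})\le0$.

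For any standard $\eta>0$, Dirichlet's theorem gives a standard integer $j>0$ and $\mathbf b\in\Z^r$ with $|\mathbf b-j\mathbf a|<\eta$. If $\eta$ is small, then $\mathbf b$ has positive entries and
\[
A(v_{\mathbf b})\le jA(v_{\mathbf a})+C_3\eta<\epsilon.
\]
But $v_{\mathbf b}$ is a positive integer multiple of $\ord_E$ for a divisor $E$ over $X$. This contradicts the assumption that $X$ is $\epsilon$-lc.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-main}

We first finish the analysis of the sequence $(X_i)$.

\begin{proposition}\label{p-point}
The integer $\ell$ is finite, and $\kappa=k$.
\end{proposition}

\begin{proof}
Suppose that $\ell$ is infinite. Then $d\ge1$ by Proposition \ref{p-fib}(2). Under either (a) or (b), there is a non-zero $\zeta\in R$ of finite positive degree.

Let $\overline S$ be the normalisation of $S$, and let $\mathfrak q$ be a homogeneous prime of height one in $\overline S$ containing $\zeta$. Since $\dim\overline S\ge2$, it defines a prime divisor on the normalisation of $F$. Let $v$ be the corresponding valuation, so that $v(\zeta)>0$. By Proposition \ref{p-alpha},
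\begin{equation}\label{e-small}
v(\zeta)+v(\sigma)/D<A(v)/2.
\end{equation}

Choose a splitting $\theta$ of level $p$ with $v(\theta)=(p-1)A(v)$, and a homogeneous $c_0\ne0$ with $c_0\overline S\subset S$. Only finitely many height one primes other than $\mathfrak q$ are zeros of $\zeta\sigma c_0$ or poles of $\theta$. Choose a homogeneous $h_0\in\overline S\setminus\mathfrak q$ which vanishes to high order along them, and put $h=h_0/\zeta$. By \eqref{e-small}, for $q\gg0$,
\[
h^q\theta^{(q-1)/(p-1)}\in c_0\sigma^{\lceil q/D\rceil}\overline S\subset\sigma^{\lceil q/D\rceil}S.
\]
Applying $\Phi^e$ gives $h\in S$. This is impossible, since $v(h)<0$. So $\ell$ is finite.

Now suppose that $d<n$. Apply Lemma \ref{l-val} to the filtration of Proposition \ref{p-fib}(4). We obtain $\nu=v+\lambda\deg$ with
\[
\nu(\sigma)/D\ge1,\qquad A(v)+\lambda\le n+\nu(\sigma)/D.
\]
Proposition \ref{p-alpha} gives $A(v)\ge0$ and $\nu(\sigma)\le C(A(v)+\lambda)\deg\sigma$. Thus
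\[
\frac{\nu(\sigma)}D\le C(n+1)\,\frac{\deg\sigma}D\cdot\frac{\nu(\sigma)}D.
\]
But $\deg\sigma/D$ is infinitesimal, because $\ell$ is finite. This contradiction shows that $d=n$, so $\kappa=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Propositions \ref{p-fib}, \ref{p-alpha} and \ref{p-point} apply to every sequence of varieties as in the theorem. So $\ell$ and $L^n$ are uniformly bounded, and there is a uniform constant $C$ such that
\begin{equation}\label{e-alpha}
v(g)\le C\deg(g)\,A(v)
\end{equation}
for all valuations $v$ of $K$ and all non-zero homogeneous $g\in R$ of positive degree. This proves (1), with $c=1/C$, and (3).

For (2), note that \eqref{e-base} and \eqref{e-alpha} give $v(R_j)\le C(2n+1)\ell A(v)$ for $j\ge(n+1)\ell$. So we can fix a bounded $j$ with $v(R_j)/j\le A(v)/4$ for all $v$. The number $h=\dim R_j$ is at most $j^nL^n+n$, so it is bounded.

Let $M=\lceil4Ch\rceil$. Choose $g_1,\dots,g_M\in R_j$ such that any $h$ of them form a basis, and put
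\[
B=\frac1{jM}\sum_{i=1}^M\divi g_i.
\]
For a divisorial valuation $v$, the sections with value greater than $v(R_j)$ form a proper subspace. It contains fewer than $h$ of the $g_i$. Hence
\[
v(B)\le\frac{A(v)}4+\frac hM\,CA(v)\le\frac{A(v)}2.
\]
So $(X,B)$ is $\epsilon/2$-lc and $jM(K_X+B)\sim0$. Taking $m$ to be a common multiple of the possible values of $jM$ completes the proof.
\end{proof}

\section{Boundedness for strongly $F$-regular singularities}\label{s-bounded}

\begin{proof}[Proof of Theorem \ref{t-bounded}]
A constant is called uniform if it depends only on $p,n,N$ and $\epsilon$. Let $y\in X$ be a closed point, and let $y'\in\Spec R$ be a closed point over $y$ other than the vertex. We show that some section of uniformly bounded positive degree does not vanish at $y$.

\medskip
\noindent\textbf{Step 1.} \emph{A filtration attached to $y'$.}

Let $\Lambda$ be the perfection of $k[[T]]$. Choose a $\Lambda$-point of $\Spec R$ whose special point is $y'$ and whose generic point is smooth. Let $I_j\subset R\otimes_k\Lambda$ be the ideal of functions vanishing to order at least $j$ at this generic point, and let $J_j\subset R$ be its reduction modulo the maximal ideal of $\Lambda$.

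The quotient $(R\otimes\Lambda)/I_j$ is finitely generated and torsion free over $\Lambda$, hence free. Therefore
\begin{equation}\label{e-colength}
J_1=\mathfrak m_{y'},\qquad J_iJ_j\subset J_{i+j},\qquad\dim_kR/J_j=\binom{j+n}{n+1}.
\end{equation}
The map $g\otimes a\mapsto\Phi^e(g)\otimes a^{1/q}$ preserves $R\otimes\Lambda$. So \eqref{e-powers} gives
\begin{equation}\label{e-J}
\Phi^e(J_{q(j+n)})\subset J_j.
\end{equation}

Let $\ini(J_j)$ be the ideal spanned by the top-degree components of elements of $J_j$. It has the same colength as $J_j$. Put $\chi(g)=\sup\{j\mid g\in\ini(J_j)\}$. This is a filtration on $R$, and \eqref{e-J} gives
\[
\chi(\Phi^e(g))\ge\chi(g)/q-n-1.
\]
It is proper. Indeed, if $\hat\chi(g)=\infty$ with $g\ne0$, then $\ini(J_j)$ contains $\ini(J_1)^j$ and $g^{o(j)}$. Its colength is then $o(j^{n+1})$, contrary to \eqref{e-colength}.

\medskip
\noindent\textbf{Step 2.} \emph{There is a uniform $\lambda_0>0$ with $\hat\chi(f)\ge\lambda_0\deg f$ for all homogeneous $f$.}

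We may assume that $f\ne0$ has positive degree. Then $f$ is good, since the local rings of $X$ are strongly $F$-regular. Lemma \ref{l-val}, with $\sigma=1$, gives $\nu=v+\lambda\deg\ge\chi$ such that
\[
\hat\chi(f)=\nu(f)\ge\lambda\deg f,\qquad A(v)+\lambda\le n+1.
\]
It remains to bound $\lambda$ from below.

By \eqref{e-alpha}, there is a uniform $C'$ with $\nu\le C'\deg$ on non-zero elements. Take $j\gg0$ and put $m_0=\lfloor j/(3C')\rfloor$. For each $m\ge(n+1)\ell$ with $\lambda m\le j/3$, choose $g_m\in R_m$ with $v(g_m)\le v(\gamma s_0^n)$, using \eqref{e-base}. Every non-zero element of $g_mR_{m_0}$ has $\nu<j$, and so lies outside $\ini(J_j)$. It follows that $\lambda>0$ and
\[
\binom{j+n}{n+1}\ge\Big(\frac j{3\lambda}-(n+1)\ell\Big)\dim R_{m_0}.
\]
Now $\dim R_{m_0}\sim L^nm_0^n/n!$, and $L^n\ge\ell^{-n}$. Letting $j\to\infty$ gives a uniform lower bound for $\lambda$.

\medskip
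\noindent\textbf{Step 3.} \emph{Conclusion.}

Apply Step 2 to a finite set of generators of $R$, and let $\delta$ be the largest of their degrees. We find that $\chi(g)\ge\frac12\lambda_0\deg g$ for all homogeneous $g$ of large degree. So for $q\gg0$ and $j=q(n+1)$, we have $R_m\subset\ini(J_j)$ whenever $m\ge2j/\lambda_0$.

Since $X$ is $F$-pure at $y$, there is $G\in R_{\ge q}$ with $\Phi^e(G)\notin\mathfrak m_{y'}$. Choose such a $G$, not necessarily homogeneous, whose top degree $m$ is minimal.

Suppose that $m\ge2j/\lambda_0+q+\delta$. Then the top component of $G$ lies in $R_{\ge q}\ini(J_j)$, so we can cancel it by subtracting an element of $R_{\ge q}J_j$. By \eqref{e-J}, this does not change $\Phi^e(G)$ modulo $\mathfrak m_{y'}$, which contradicts minimality.

Hence, for $q\gg0$, all components of $\Phi^e(G)$ have degree between $1$ and $2(n+1)/\lambda_0+1$. One of them does not vanish at $y$.

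It follows that there is a uniform $m$ such that $mL$ is Cartier and base point free. We may also take $m\ge\ell$. Then $|mL|$ defines a finite birational morphism onto a variety of degree at most $m^nV$, in a projective space of dimension less than $m^nV+n$. Such varieties form a bounded family over $\mathbb F_p$. By noetherian induction, so do their normalisations, and $X$ is one of them.
\end{proof}

\begin{thebibliography}{vdDS84}

\bibitem[Ale94]{Ale} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994).

\bibitem[AI20]{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

\bibitem[Ber90]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

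\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BL21]{BL} H.~Blum and Y.~Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[Can20]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, Pure Appl. Math. Q. \textbf{16} (2020).

\bibitem[CTW17]{CTW} P.~Cascini, H.~Tanaka and J.~Witaszek, \emph{On log del Pezzo surfaces in large characteristic}, Compos. Math. \textbf{153} (2017).

\bibitem[CP19]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[Cut22]{Cut} S.~D.~Cutkosky, \emph{Local uniformization of Abhyankar valuations}, Michigan Math. J. \textbf{71} (2022).

\bibitem[DS16]{DS} R.~Datta and K.~E.~Smith, \emph{Frobenius and valuation rings}, Algebra Number Theory \textbf{10} (2016); correction, \textbf{11} (2017).

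\bibitem[vdDS84]{vdDS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984).

\bibitem[Eff26]{FS} \emph{Effective boundedness of Fano varieties from global $F$-signature}, arXiv:2612.27458.

\bibitem[HK03]{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Jia26]{Jia} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[JM12]{JM} M.~Jonsson and M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[LM09]{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Liu26]{Liu} J.~Liu, \emph{Boundedness of Fano threefolds in large characteristic, I--III}, preprints, November 2026.

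\bibitem[MS14]{MS} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem[Rep26]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Xu20]{Xu} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\end{thebibliography}

\end{document}
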